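\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\ra}{\rightarrow}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Conjugate simply connected threefolds\\ with any prescribed pattern of homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every partition of the archimedean places of a number field $K$ is realized by a smooth projective threefold over $K$. The complex manifolds attached to two places are diffeomorphic if the places lie in the same part, and have non-isomorphic integral cohomology rings otherwise. These manifolds are simply connected and share one rational homotopy type. In particular, every automorphism of $\Qbar$ other than the identity and complex conjugation changes the homotopy type of some simply connected threefold. The dimension cannot be lowered.
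\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $K$. Each embedding $\sigma:K\hookrightarrow\CC$ turns $X$ into a compact complex manifold $X_\sigma$. By the comparison theorems for the \'etale topology \cite{SGA4, AM}, these manifolds have the same Betti numbers, the same $l$-adic cohomology rings and the same profinite homotopy type. Complex conjugation is moreover a diffeomorphism from $X_\sigma$ to $X_{\bar\sigma}$.

Serre \cite{Se} discovered that the $X_\sigma$ need not have the same fundamental group, and Abelson \cite{Ab} found non-homeomorphic conjugates with finite fundamental group. Serre's phenomenon is now known to involve the whole absolute Galois group. By work of Bauer, Catanese and Grunewald \cite{BCG} and of Gonz\'alez-Diez and Jaikin-Zapirain \cite{GJ}, every automorphism of $\Qbar$ other than the identity and complex conjugation changes the fundamental group of some surface.

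Much less is known about the invariants that remain when the fundamental group is set aside. Answering questions of Grothendieck and of Reed \cite{Re}, Charles \cite{Ch} showed that the real cohomology algebra of $X_\sigma$ can depend on $\sigma$. Schreieder \cite{Sch} then gave simply connected examples in every dimension at least $4$. For open varieties, integral invariants have been used by Shimada \cite{Shi} and by Shen and Zhang \cite{SZ}. Each of these constructions concerns special number fields: Charles detects the action of $\sigma$ on a pair of imaginary quadratic fields, and Schreieder's simply connected varieties are defined over cyclotomic fields. In the other direction, two conjugate simply connected surfaces have isomorphic intersection forms, so they are homeomorphic by Freedman's theorem \cite{Fr}.

The problem behind all these examples is the following.
\begin{center}
Given $K$, which of the manifolds $X_\sigma$ can be homeomorphic to one another?
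\end{center}
We show that the relation between $\sigma$ and $\bar\sigma$ is the only constraint, already for simply connected threefolds.

\begin{thm}\label{intro}
Let $K$ be a number field, and let $\sim$ be an equivalence relation on its complex embeddings such that $\sigma\sim\bar\sigma$ for all $\sigma$. There is a smooth projective threefold $X$ over $K$ with the following properties.
\begin{enumerate}
\item The manifolds $X_\sigma$ are simply connected and have the same rational homotopy type.
\item If $\sigma\sim\tau$, then $X_\sigma$ and $X_\tau$ are diffeomorphic.
\item If $\sigma\not\sim\tau$, the graded rings $H^*(X_\sigma,\ZZ)$ and $H^*(X_\tau,\ZZ)$ are not isomorphic.
\end{enumerate}
\end{thm}

The relation $\sim$ is not required to be compatible with the Galois action. If an automorphism of $\Qbar$ is neither the identity nor complex conjugation, this is already visible on some number field. Taking the finest relation on that field, we get the following.

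\begin{cor}\label{faithful}
Let $\sigma$ be an automorphism of $\Qbar$ other than the identity and complex conjugation. There is a smooth projective threefold $X$ over $\Qbar$ such that $X$ and $X^\sigma$ are simply connected and have non-isomorphic integral cohomology rings.
\end{cor}

We are not aware of a proof in the literature of corollary \ref{faithful} for simply connected projective varieties of any dimension, nor of a realization of all relations $\sim$ by varieties with arbitrary fundamental group.

The main step is to build a variety $P$ whose second cohomology group retains very little of a dessin d'enfant. It records whether two marked vertices are adjacent, and when they are not, it records nothing more. The information is stored in a definite lattice of transcendental classes. Such lattices come from the elliptic modular surfaces of Shioda \cite{Shio}, and ours is computed by a twisted form of the method of Degtyarev \cite{De}. The idea of separating conjugates by definite transcendental lattices is due to Shimada \cite{Shi}. As in Voisin's work \cite{Vo} and in \cite{Ch}, we use blow-ups to make the lattices visible in the cohomology ring. As in \cite{Sch}, we lower the dimension by taking complete intersections.

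\section{Statement of the theorem}

We regard $K$ and $\Qbar$ as subfields of $\CC$. Choose a function $m$ from the complex embeddings of $K$ to the positive integers whose level sets are the classes of $\sim$. In particular, $m(\bar\sigma)=m(\sigma)$. The conjugate of an algebraic object by a field automorphism $\sigma$ is denoted by a superscript $\sigma$, so that $(Y^\gamma)^\sigma=Y^{\sigma\gamma}$.

We put
$$\omega=e^{2\pi i/3},\qquad R=\ZZ[\omega],\qquad \theta=1-\omega,\qquad B=\PP^1\setminus\{0,1,\infty\}.$$
The group of units of $R$ is $\mu_6$. If $\varepsilon\in\mu_6$ has order $6$, then $1-\varepsilon$ is a unit.

\paragraph{The curve $C$.}
Let $\alpha$ generate the Galois closure $K'$ of $K$, and let $E$ be an elliptic curve over $\Qbar$ with $j$-invariant $\alpha$. By Belyi's theorem \cite{Be}, there is a finite map $\beta:E\ra\PP^1$ unramified over $B$. Consider
$$\rho(z)=\frac{(z^2+1)^4}{16z^2(z^2-1)^2}=1+\frac{(z^4-6z^2+1)^2}{16z^2(z^2-1)^2}.$$
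This is the quotient of $\PP^1$ by a dihedral group of order $8$. It is unramified over $B$, and it sends $0$, $1$ and $\infty$ to $\infty$. Let $\pi:C\ra\PP^1$ be the Galois closure of $\rho\circ\beta$, let $G$ be its group, and let $C^\circ=\pi^{-1}(B)$. We call the points of $C\setminus C^\circ$ \emph{cusps}. The ramification index of $\pi$ is $4$ over $0$, is $2$ over $1$, and is even over $\infty$. The numbers of cusps over these three points are multiples of $2$, $4$ and $4$ respectively. The group $G$ is not cyclic, and $|G|\geq 8$.

The preimage of $\PP^1(\RR)$ cuts $C$ into a set $\mathcal F$ of $2|G|$ triangles, each with one vertex over each of $0$, $1$ and $\infty$. Choose an edge over $[0,1]$, and let $v$ and $w$ be its ends over $0$ and $1$. The cusp $v$ lies on $8$ triangles, and $w$ lies on $4$.

Choose a character $\chi:\pi_1(C^\circ)\ra\mu_6$ whose value $\chi_s$ on a small positive loop around a cusp $s$ is
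\begin{equation}\label{chi}
\chi_s=\left\{\begin{array}{ll}
\omega & \text{if $s=v$ or $s=w$,}\\
-\bar\omega & \text{for the other cusps over $0$ and $1$,}\\
-\omega \text{ or } -\bar\omega & \text{for the cusps over $\infty$.}
\end{array}\right.
\end{equation}
Such a character exists as soon as the product of the $\chi_s$ is $1$. This can be arranged, since the number of minus signs is even and there are at least two cusps over $\infty$. Let $\mathcal L$ be the local system of free $R$-modules of rank $1$ with monodromy $\chi$.

\paragraph{The variety $P$.}
Let $\mathcal E\ra B$ be the Legendre family $y^2=x(x-1)(x-z)$. The ring $R$ acts on $\mathcal E\otimes_\ZZ R=\mathcal E\times_B\mathcal E$. Pull this abelian scheme back to $C^\circ$, twist it by the $\mu_6$-torsor defined by $\chi$, and take the Weil restriction along $C^\circ\ra B$. We obtain an abelian scheme $U\ra B$ over $\Qbar$, with an action of $\mu_6$. Its fibre over $b$ is
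$$\mathcal E_b\otimes_\ZZ\Lambda_b,\qquad\text{where}\quad\Lambda_b=\bigoplus_{\pi(c)=b}\mathcal L_c.$$
By equivariant resolution of singularities, $U$ has a smooth projective $\mu_6$-equivariant compactification $P$ to which the projection extends as a morphism $f:P\ra\PP^1$. Let $d$ be the dimension of $P$, and let $h$ be a very ample $\mu_6$-invariant class. Let $N\subset\mathrm{Pic}(P)$ be the subgroup generated by $h$ and the irreducible components of the divisor $P\setminus U$. Fix a Galois number field $L\supset K'$ over which all these data are defined.

\paragraph{The threefold $X$.}
Let $I$ be the set of pairs $(\gamma,j)$ with $\gamma\in\Gal(L/\QQ)$ and $1\leq j\leq m(\gamma^{-1}|_K)$, and put
$$Z=\prod_{(\gamma,j)\in I}P^\gamma.$$
The group $\Gal(L/K)$ acts freely on $I$ by left multiplication, so $Z$ descends to $K$ as a product of Weil restrictions. Conjugating on each factor, we view $N^I$ as a group of line bundles on $Z_L$. The group $\Gal(L/K)$ acts on it by permuting the coordinates. The very ample bundle $(h,\ldots,h)$ descends to $K$, and we still call it $h$. Let $Y\subset Z$ be a smooth threefold over $K$ which is a complete intersection of members of $|h|$.

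Choose a finite set $\mathcal A\subset N^I$ of very ample classes such that
\begin{itemize}
\item the group of all permutations of $I$ preserves $\mathcal A$ and acts freely on it,
\item no two elements of $\mathcal A$ are proportional,
\item $\mathcal A$ still spans $N^I_\QQ$ after any three of its elements are removed.
\end{itemize}
Since very ample classes are Zariski dense in $N^I_\QQ$, the union of the orbits of sufficiently many general ones will do.

For $A\in\mathcal A$, let $C_A\subset Y_L$ be a curve cut out by a member of $|A|$ and a member of $|h|$. We choose the $C_A$ smooth, connected, pairwise disjoint and permuted by $\Gal(L/K)$. To do so, make a general choice over $L$ for one $A$ in each Galois orbit, and take its conjugates. This works by Bertini's theorem, because the points of an $L$-vector space are Zariski dense in the product of its conjugates. The union of the $C_A$ is defined over $K$, and we let $X$ be the blow-up of $Y$ along it.

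\bigskip

Here is the precise form of theorem \ref{intro}.

\begin{thm}\label{th}
The manifolds $X_\sigma$ are simply connected, and their rational cohomology algebras are isomorphic. For two embeddings $\sigma$ and $\tau$ of $K$, the following conditions are equivalent:
\begin{enumerate}
\item $m(\sigma)=m(\tau)$;
\item $X_\sigma$ and $X_\tau$ are diffeomorphic;
\item the graded rings $H^*(X_\sigma,\ZZ)$ and $H^*(X_\tau,\ZZ)$ are isomorphic.
\end{enumerate}
\end{thm}

The assertion on rational homotopy types in theorem \ref{intro} follows, because compact K\"ahler manifolds are formal over $\QQ$ \cite{DGMS, Su}.

\section{Proof of the theorem}

We first show that the adjacency of $v$ and $w$ singles out one archimedean place of $K'$. We then compute a lattice which detects this adjacency, and locate it in the cohomology of $P$. Theorem \ref{th} is the conjunction of propositions \ref{same} and \ref{different}, which are proved in the last subsection.

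\subsection{Some combinatorics}

For an automorphism $\sigma$ of $\CC$, the map $\pi^\sigma$ triangulates $C^\sigma$. Let $\nu(\sigma)$ be the number of triangles having both $v^\sigma$ and $w^\sigma$ as vertices. It depends only on $\sigma|_L$, and it is positive exactly when $v^\sigma$ and $w^\sigma$ are joined by an edge. Thus $\nu(\mathrm{Id})>0$.

The next statement is a variant of the faithfulness of the Galois action on marked triangle curves, proved in \cite{BCG}.

\begin{prop}\label{adj}
If $\nu(\sigma)>0$, then $\sigma$ acts on $K'$ as the identity or as complex conjugation.
\end{prop}

\begin{proof}
Complex conjugation preserves $\PP^1(\RR)$, so $\nu(\bar\sigma)=\nu(\sigma)$. We may therefore assume that $\sigma(i)=i$, and we will prove that $\sigma(\alpha)=\alpha$.

Let $g_0\in G$ be the element which fixes $v$ and acts on its tangent line by $i$. Let $g_1\in G$ be the involution fixing $w$, and let $e$ be an edge from $v$ to $w$. The group $G$ acts simply transitively on the edges over $[0,1]$. Turning counterclockwise around the end of $ge$ over $0$, the next such edge is $gg_0e$. Around the end over $1$, it is $gg_1e$.

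The group $G$ also acts on $C^\sigma$. There $g_1$ fixes $w^\sigma$, and $g_0$ fixes $v^\sigma$ and acts on its tangent line by $\sigma(i)=i$. If $e'$ is an edge from $v^\sigma$ to $w^\sigma$, the same description therefore holds with $e'$ in place of $e$. So the bijection $ge\mapsto ge'$ respects the monodromy of the two coverings, and it comes from a $G$-equivariant isomorphism $C\simeq C^\sigma$. Since $E$ is the quotient of $C$ by a subgroup of $G$, we get $E\simeq E^\sigma$. Comparing $j$-invariants gives $\sigma(\alpha)=\alpha$.
\end{proof}

The variety $P^\sigma$ is obtained by the same construction as $P$, starting from $C^\sigma$ and the conjugate $\mu_6$-torsor. The local monodromy of a Galois covering at a point of index $r$ is the element which acts on the tangent line by $e^{2\pi i/r}$. Hence the conjugate torsor has the local monodromies (\ref{chi}) if $\sigma(\omega)=\omega$, and their inverses otherwise.

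From here up to proposition \ref{compare}, we work with an arbitrary conjugate and omit the superscript. This means that \emph{$v$ and $w$ are not assumed to be adjacent}, and that all the $\chi_s$ may have been inverted.

\subsection{A definite lattice}

Let $\mathcal V$ be the local system of first homology groups of the Legendre family, with its intersection form $\langle\ ,\ \rangle$. Its monodromy is unipotent at $0$ and $1$, and is minus a unipotent at $\infty$. After pulling back to $C^\circ$, it is thus unipotent at every cusp. The local system $\mathcal M=\mathcal V\otimes\mathcal L$ on $C^\circ$ carries the perfect skew-hermitian pairing
$$\langle a\otimes y,a'\otimes y'\rangle=\langle a,a'\rangle\, y\overline{y'}\in R.$$
We put
$$T=H^1_c(C^\circ,\mathcal M)=H_1(C^\circ,\mathcal M),\qquad T^\#=H^1(C^\circ,\mathcal M).$$

Let $S_s$ be a small circle around the cusp $s$. The monodromy of $\mathcal M$ along $S_s$, minus the identity, has determinant $(\chi_s-1)^2$ over $R$. This is nonzero, and it is a unit unless $s$ is $v$ or $w$. We therefore have an exact sequence
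\begin{equation}\label{boundary}
0\ra T\ra T^\#\ra H^1(S_v,\mathcal M)\oplus H^1(S_w,\mathcal M),
\end{equation}
whose last term is finite. We also get $H_0(C^\circ,\mathcal M)=0$. By the universal coefficient theorem, $T^\#$ is the dual lattice of $T$ for the hermitian intersection form.

\begin{prop}\label{lattice}
Up to the sign of the form, $T$ is isometric as a hermitian $R$-module to
$$\{x\in R^{\mathcal F}\ :\ \ell_v(x)\equiv\ell_w(x)\equiv 0 \bmod\theta\},$$
endowed with the form $\sum_\Delta|x_\Delta|^2$. Here $\ell_s$ is a linear form whose coefficient on $x_\Delta$ is a unit if $s$ is a vertex of $\Delta$, and is zero otherwise.
\end{prop}

\begin{proof}
Under the classical uniformization of $B$ by the upper half-plane, the two components of $\CC\setminus\RR$ lift to the triangles of the Farey tessellation. The system $\mathcal V$ becomes $\ZZ^2$, and the vanishing cycle at a cusp is the corresponding primitive vector, up to sign. Number the vertices of a triangle $\Delta\in\mathcal F$ counterclockwise by $\ZZ/3$. Their vanishing cycles can then be signed so that $a_1+a_2+a_3=0$. We have $\langle a_i,a_{i+1}\rangle=\pm1$, with a sign independent of $i$ and $\Delta$, since $SL_2(\ZZ)$ acts transitively on the oriented Farey edges. We may assume that this sign is $+$. We also trivialize $\mathcal L$ on each triangle.

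The curve $C^\circ$ retracts onto the trivalent graph dual to the triangulation, and $T$ is the group of cycles on this graph with coefficients in $\mathcal M$. For a cycle $z$, let $z_i$ be the vector leaving $\Delta$ through the side opposite to the vertex $i$, and write
$$z_i=a_{i+1}\otimes p_i+a_{i+2}\otimes q_i,\qquad p_i,q_i\in R.$$
The cycle condition $z_1+z_2+z_3=0$ says that the three numbers $q_{i+1}+p_{i+2}$ are equal. We call their common value $x_\Delta$.

\smallskip

Let us determine the image of $z\mapsto x$. The vector crossing a side has one coordinate for each end of that side. The equation $q_{i+1}+p_{i+2}=x_\Delta$ involves only coordinates attached to the vertex $i$. So, for a given $x$, the equations split into one system for each cusp $s$.

Let $\Delta_1,\ldots,\Delta_r$ be the triangles around $s$, in cyclic order. Let $y_k$ be the coordinate attached to $s$ of the vector entering $\Delta_k$ from the preceding triangle, computed in a frame transported around $s$. The system reads
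$$y_{k+1}-y_k=\varepsilon_kx_{\Delta_k}\quad(1\leq k\leq r),\qquad y_{r+1}=\chi_s^{\pm1}y_1,$$
where the $\varepsilon_k$ are units. Put $\ell_s(x)=\sum\varepsilon_kx_{\Delta_k}$. The system has a solution, which is then unique, exactly when
\begin{equation}\label{cusp}
(\chi_s^{\pm1}-1)\,y_1=\ell_s(x)
\end{equation}
has one. This is no condition if $\chi_s$ has order $6$, and it is the stated congruence for $s=v$ or $s=w$. Hence $z\mapsto x$ is a bijection onto the module in the statement.

\smallskip

A hermitian form is determined by its real part, so it remains to compute the self-intersection of $z$ using the alternating pairing $\re\langle\ ,\ \rangle$. Push each half-edge of the graph to its counterclockwise side, and move each vertex into the sector between its first and second half-edges. Crossings of an edge with its own copy contribute zero. Near each vertex there is exactly one other crossing, between the first half-edge and the copy of the third, and its sign is the same at all vertices. Since $z_3=-z_1-z_2$, the self-intersection is $\sum_\Delta\re\langle z_1,z_2\rangle$, up to a global sign.

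Write $(p,q)=\re(p\bar q)$. Substituting $q_i=x_\Delta-p_{i+1}$ gives
$$\re\langle z_1,z_2\rangle=(p_1,p_2)-(p_1,q_2)+(q_1,q_2)=|x_\Delta|^2-\sum_{i}(p_i,q_i).$$
Consider a side whose ordered basis of vanishing cycles is $(a,b)$ in one of its two triangles. In the other triangle the basis is $\pm(b,-a)$, and the outgoing vector is the opposite one. So the coordinates $(p,q)$ become $(-q,p)$, up to a common unit. The terms $(p_i,q_i)$ therefore cancel in pairs, leaving $\sum_\Delta|x_\Delta|^2$.
\end{proof}

From now on we write $(t,t')=\re\sum_\Delta x_\Delta\overline{x'_\Delta}$ for the resulting positive definite form on $T$. The forms $\ell_v$ and $\ell_w$ have supports of sizes $8$ and $4$, so they are independent modulo $\theta$, and $T$ has index $9$ in $R^{\mathcal F}$.

The vectors of norm $1$ in $T$ are the unit multiples of the basis vectors attached to triangles which contain neither $v$ nor $w$. Such triangles exist, since $2|G|>12$. For the conjugate by $\sigma$, the number of shortest nonzero vectors of $T$ is thus
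\begin{equation}\label{kiss}
6\,\big(2|G|-12+\nu(\sigma)\big).
\end{equation}

Put $D(r)=\{x\in R^r:\sum x_k\equiv0\bmod\theta\}$.

\begin{lem}\label{glue}
Suppose that $v$ and $w$ are not adjacent. Then $T$ is an orthogonal sum
$$T=D(8)\oplus D(4)\oplus R^{2|G|-12}.$$
In the corresponding decomposition $T^\#/T=Q_v\oplus Q_w$, both summands are isomorphic to $R/3R$. Moreover, $Q_v$ is the kernel of restriction to $S_w$, and $Q_w$ is the kernel of restriction to $S_v$.
\end{lem}

\begin{proof}
The supports of $\ell_v$ and $\ell_w$ are disjoint, so we get the first decomposition by multiplying the coordinates by units. The module $D(r)^\#/D(r)$ has order $9$. It contains the class of the linear form $\theta^{-1}\sum x_k$. Its multiple $\sum x_k$ is represented by the vector $(1,\ldots,1)$, which is not in $D(r)$ when $r$ is prime to $3$. For $r=8$ and $r=4$, the module is therefore generated by this class, and is isomorphic to $R/\theta^2R=R/3R$.

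By (\ref{cusp}), this generator of $Q_v$ is, up to a unit, the linear form $z\mapsto y_1$ attached to $v$. It is given by a cochain supported on a single edge of the dual graph, which crosses a side ending at $v$. The circuit around $w$ does not use that edge. So $Q_v$ restricts to zero on $S_w$, and likewise $Q_w$ restricts to zero on $S_v$. By (\ref{boundary}) the two kernels have zero intersection, so they are equal to $Q_v$ and $Q_w$.
\end{proof}

\subsection{The cohomology of $P$}

For a smooth projective variety of dimension $k\geq3$ with an ample class $h$, we consider on $H^2$ the forms
$$\mu(\xi,\xi',\xi'')=\int\xi\,\xi'\,\xi''\,h^{k-3},\qquad\varphi(\xi)=\int\xi\,p_1\,h^{k-3},$$
where $p_1=c_1^2-2c_2$ is the first Pontryagin class. For $n\in N_\QQ$, let $a(n)$ be the rational number such that $n|_U=a(n)\,h|_U$.

\begin{prop}\label{structure}
The variety $P$ is simply connected, and $H_2(P,\ZZ)$ is torsion-free. The lattice $T$ embeds as a primitive subgroup of $H^2(P,\ZZ)$, in such a way that the following hold.
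\begin{enumerate}
\item We have $H^2(P,\QQ)=N_\QQ\oplus T_\QQ$, and the projection of $H^2(P,\ZZ)$ to $T_\QQ$ is contained in $T^\#$.
\item The class $c_1(P)$ lies in $N_\QQ$, and $\varphi$ vanishes on $T$.
\item There is a nonzero rational number $\lambda$ such that, for all $t,t',t''\in T$ and $n,n'\in N$,
$$\mu(t,n,n')=\mu(t,t',t'')=0,\qquad\mu(t,t',n)=\lambda\,a(n)\,(t,t').$$
\end{enumerate}
\end{prop}

The proof rests on two lemmas. Let $F$ be the fibre of $f$ over a point of the upper half-plane, and write $H_1(F,\ZZ)=V\otimes\Lambda$. This group is the stalk of $\pi_*\mathcal M$, so it carries the alternating form $\re\langle\ ,\ \rangle$.

\begin{lem}\label{fibre}
The image of $H_2(F,\ZZ)$ in $H_2(P,\ZZ)$ is infinite cyclic, and $h|_F$ is a nonzero multiple of $\re\langle\ ,\ \rangle$.
\end{lem}

\begin{proof}
We have $H_2(F,\ZZ)=\bigwedge^2(V\otimes\Lambda)$. Let $a_1,a_2,a_3\in V$ be the three vanishing cycles. We first show that $\bigwedge^2(a_i\otimes\Lambda)$ maps to zero in $H_2(P,\ZZ)$.

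Let $C'\ra C$ be a finite covering, unramified over $C^\circ$, on which the local system $\pi_*\mathcal L$ becomes trivial, and choose a basis of $\Lambda$. Let $S\ra C'$ be the minimal elliptic surface obtained from the Legendre family. It is semistable. Let $S'\subset S$ be the locus where it is smooth over $C'$. The pull-back of $U$ is open in the smooth variety
$$W=S\times_{C'}S'\times_{C'}\cdots\times_{C'}S'.$$
The resulting rational map from $W$ to $P$ is defined outside a subset of complex codimension at least $2$. Removing such a subset does not change $H_2(W,\ZZ)$.

Move the fibre along a path to the relevant cusp. In the first factor, the circle $a_i$ sweeps out a disc centred at a node. In any other factor, it can be made to converge to a circle in a component $\CC^*$ of the fibre of $S'$. So the product of these two circles bounds a solid torus in $W$. Since any basis vector of $\Lambda$ can be put first, our claim follows.

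The quotient of $\bigwedge^2(V\otimes\Lambda)$ by the subgroups attached to $a_1$ and $a_2$ is $\Lambda\otimes\Lambda$. Since $a_3=-a_1-a_2$, the third subgroup imposes the relations $y\otimes y'=y'\otimes y$. Hence the map to $H_2(P,\ZZ)$ factors through the coinvariants of $\pi_1(B)$ in $\Sym^2_\ZZ\Lambda$. We show that these coinvariants are cyclic.

As a $\pi_1(C^\circ)$-module, $\Lambda$ is a sum of copies of $R$, on which the group acts through the translates of $\chi$ by $G$. Consider a cross term of $\Sym^2\Lambda$. It is a copy of the ring $R\otimes_\ZZ R$, on which the loops around the cusps act by the elements $\chi_s\otimes\chi_{gs}$, for a fixed $g\neq1$. The stabilizers of $v$ and $w$ generate $G$ in the original curve, and $G$ is not cyclic. So the involution fixing $w$ does not fix $v$, and this remains true after conjugation. Thus $g$ moves $v$ or $w$. There is also a cusp $s$ over $1$ such that neither $s$ nor $gs$ is $w$. Possibly after exchanging $\omega$ and $\bar\omega$, the coinvariants are therefore a quotient ring of $R\otimes R$ in which
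$$-\omega\otimes\bar\omega=1\qquad\text{and}\qquad\bar\omega\otimes\bar\omega=1.$$
Cubing the first relation gives $2=0$. The two relations then give $\omega\otimes1=1$, hence $3=0$. So the cross terms contribute nothing.

A diagonal term $\Sym^2R$ has the basis $1\cdot\omega$, $\omega\cdot\omega^2$, $\omega^2\cdot1$, which $\mu_3$ permutes cyclically. Its coinvariants are thus cyclic. Finally, $\pi_1(B)$ permutes the diagonal terms transitively. This proves that the coinvariants of $\Sym^2\Lambda$ are cyclic.

Both $h|_F$ and $\re\langle\ ,\ \rangle$ are nonzero homomorphisms $H_2(F,\ZZ)\ra\QQ$ which factor through this cyclic group, and the first factors through $H_2(P,\ZZ)$. The lemma follows.
\end{proof}

\begin{lem}\label{tube}
Let $\Omega$ be a small disc centred at $0$, $1$ or $\infty$. Then $H_1(f^{-1}(\Omega),\ZZ)=0$.
\end{lem}

\begin{proof}
The group is a quotient of the first homology group of $U\cap f^{-1}(\Omega)$. It is therefore generated by $H_1(F,\ZZ)$ and a loop in the zero section. Let $M$ be the local monodromy. The endomorphism $M-1$ of $H_1(F,\QQ)$ is invertible. For $y\in H_1(F,\ZZ)$, the vector $(M-1)^{-1}y$ defines a torsion point of $F$ fixed by $M$, hence a section over the punctured disc. The loop in this section differs in homology from the loop in the zero section by $\pm y$. A torsion section is a branch of an algebraic curve in $P$, so it extends over $\Omega$. All these loops therefore bound, including the one in the zero section.
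\end{proof}

\begin{proof}[Proof of proposition \ref{structure}]
The group $\pi_1(P)$ is a quotient of $\pi_1(U)$, and the zero section extends to a map $\PP^1\ra P$. So $\pi_1(P)$ is a quotient of the coinvariants of the monodromy in $H_1(F,\ZZ)$. These are $H_0(C^\circ,\mathcal M)=0$.

The local system $R^1f_*\ZZ$ on $B$ is the $\ZZ$-dual of $\pi_*\mathcal M$. We identify it with $\pi_*\mathcal M$ by means of the perfect pairing $\mathrm{Tr}_{\QQ(\omega)/\QQ}(\langle\ ,\ \rangle/\sqrt{-3})$. The Leray spectral sequences then give exact sequences
$$0\ra H^2_c(B,\ZZ)\ra H^2_c(U,\ZZ)\ra T\ra0,$$
$$0\ra T^\#\ra H^2(U,\ZZ)\ra H^2(F,\ZZ).$$
We identify $T$ with the group of classes in $H^2_c(U,\ZZ)$ which vanish on the zero section, and we map it to $H^2(P,\ZZ)$. This map is injective, since its composite with restriction to $U$ is the inclusion $T\subset T^\#$. An element $\varepsilon\in\mu_6$ acts on $T$ by pull-back as the scalar $\bar\varepsilon$.

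\smallskip

The group $H_2(P,U;\ZZ)$ is free on the components of $P\setminus U$, so a torsion class in $H_2(P,\ZZ)$ comes from a class in $H_2(U,\ZZ)$. The latter pairs to zero with $T$, which has finite index in $T^\#$. Its image in the torsion-free group $H_1(B,\pi_*\mathcal M)$ is thus zero, so it comes from $H_2(F,\ZZ)$. By lemma \ref{fibre}, the torsion class is zero.

Let $t\in H^2(P,\ZZ)$ have a nonzero multiple in $T$. That multiple vanishes on the three sets $f^{-1}(\Omega)$, whose second cohomology is torsion-free by lemma \ref{tube}. So $t$ vanishes there too. Then $t|_U$ is an element of $T^\#$ which restricts to zero on $S_v$ and $S_w$, and it lies in $T$ by (\ref{boundary}). Since $T_\QQ$ injects into $H^2(U,\QQ)$ and $H^2(P,\ZZ)$ is torsion-free, $T$ is primitive.

\smallskip

Let $\xi\in H^2(P,\QQ)$. By lemma \ref{fibre}, $\xi|_F$ is a multiple of $h|_F$. So $\xi|_U=c\,h|_U+t$ for a unique $c\in\QQ$ and a unique $t\in T_\QQ$. The kernel of restriction to $U$ is spanned by the components of $P\setminus U$, which gives $H^2(P,\QQ)=N_\QQ\oplus T_\QQ$. Suppose that $\xi$ is integral. The classes
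$$\xi-(-1)^*\xi\qquad\text{and}\qquad 2\xi-\omega^*\xi-\bar\omega^*\xi$$
restrict to $2t$ and $3t$ on $U$. They are integral and vanish on $F$, so $2t$ and $3t$ lie in $T^\#$. Hence $t\in T^\#$, which proves the first assertion.

The involution $-1$ of $P$ fixes $h$ and the Chern classes, preserves $N_\QQ$, and acts as $-1$ on $T$. This gives the second assertion, as well as $\mu(t,t',t'')=\mu(t,h,h)=0$. Since $t$ has compact support in $U$, we have $t\,n=a(n)\,t\,h$. It only remains to compute $\mu(t,t',h)$. The Leray spectral sequence is multiplicative, so up to sign this is the cup product on $H^1_c(B,R^1f_*\QQ)$ defined by the pairing
$$(y,y')\mapsto\int_Fy\,y'\,h^{d-2}$$
on $H^1(F,\QQ)$. That pairing is a nonzero multiple of the form dual to $h|_F$. By lemma \ref{fibre}, it becomes a nonzero multiple of $\re\langle\ ,\ \rangle$ under our identification. We conclude by proposition \ref{lattice}.
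\end{proof}

We now restore the superscripts and compare two conjugates.

\begin{prop}\label{compare}
Let $\sigma$ and $\tau$ be automorphisms of $\CC$. There is an isomorphism
$$\Psi:H^2(P^\sigma,\QQ)\ra H^2(P^\tau,\QQ)$$
which sends $n^\sigma$ to $n^\tau$ for all $n\in N$, and preserves $c_1$, $\mu$ and $\varphi$. If $\nu(\sigma)=\nu(\tau)=0$, it can be chosen to map $H^2(P^\sigma,\ZZ)$ onto $H^2(P^\tau,\ZZ)$.
\end{prop}

\begin{proof}
Comparison with \'etale cohomology with coefficients in $\Zhat(1)$ gives an isomorphism
$$\psi:H^2(P^\sigma,\ZZ)\otimes\Zhat\ra H^2(P^\tau,\ZZ)\otimes\Zhat.$$
It sends $n^\sigma$ to $n^\tau$, preserves $c_1$, $\mu$ and $\varphi$, and commutes with the action of $\mu_6$.

The form $\mu(h,\cdot,\cdot)$ is nondegenerate by the hard Lefschetz theorem. By proposition \ref{structure}, $T$ is the orthogonal complement of $N$ for this form. So $\psi$ restricts to an $R$-linear isomorphism $T^\sigma\otimes\Zhat\ra T^\tau\otimes\Zhat$ which preserves $\mu(h,\cdot,\cdot)$. Both lattices have index $9$ in $R^{2|G|}$, so a comparison of discriminants shows that their constants $\lambda$ have the same absolute value. They also have the same sign. Indeed, the signature of $\mu(h,\cdot,\cdot)$ on $H^2$ is determined by the Hodge numbers, its signature on $N$ is determined by intersection numbers, and conjugation changes neither.

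By proposition \ref{lattice}, there is an isometry $u:T^\sigma_\QQ\ra T^\tau_\QQ$. Let $\Psi$ be the direct sum of $u$ and the map $n^\sigma\mapsto n^\tau$. Proposition \ref{structure} shows that $\Psi$ preserves $c_1$, $\mu$ and $\varphi$.

\smallskip

Suppose now that $\nu(\sigma)=\nu(\tau)=0$. Consider the maps from $H^2(U,\ZZ)$ to the stalks of the second direct image of $\ZZ$ under $U\ra\PP^1$. At a point of $B$, the kernel is $T^\#$. At $0$ and at $1$, the kernels are the subgroups of $T^\#$ of classes vanishing on $S_v$ and on $S_w$. Artin's theorem identifies \'etale and classical direct images with finite coefficients (\cite{SGA4}, Exp.~XVI, 4.1), and all the groups involved are finitely generated. So $\psi$ respects the completions of these three kernels. By lemma \ref{glue}, it induces $R$-linear isomorphisms
$$Q^\sigma_v\ra Q^\tau_v\qquad\text{and}\qquad Q^\sigma_w\ra Q^\tau_w.$$

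Take for $u$ an $R$-linear isometry $T^\sigma\ra T^\tau$ which respects the three summands of lemma \ref{glue}. The map $\mu_6\ra(R/3R)^*$ is bijective. After multiplying $u$ by a unit on each of the first two summands, we may therefore assume that $u$ and $\psi$ induce the same map on $T^\#/T$.

Let $\xi\in H^2(P^\sigma,\ZZ)$, and let $t$ be its component in $T^\sigma_\QQ$. Since $t$ lies in the dual lattice,
$$\Psi(\xi)-\psi(\xi)=u(t)-\psi(t)\in T^\tau\otimes\Zhat.$$
Thus the rational class $\Psi(\xi)$ lies in $H^2(P^\tau,\ZZ)\otimes\Zhat$, which means that it is integral. The same argument applies to $\Psi^{-1}$.
\end{proof}

\subsection{Analysis of the cohomology ring}

Let $\sigma$ be an embedding of $K$, and extend it to an automorphism of $L$. Then $Z_\sigma$ is the product of the $P^{\sigma\gamma}$ for $(\gamma,j)\in I$. For $\delta\in\Gal(L/\QQ)$, the factor $P^\delta$ occurs $m(\delta^{-1}\sigma|_K)$ times. If $\nu(\delta)>0$, proposition \ref{adj} shows that $\delta^{-1}\sigma|_K$ is $\sigma$ or $\bar\sigma$. Hence
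\begin{equation}\label{count}
\text{each $P^\delta$ with $\nu(\delta)>0$ occurs exactly $m(\sigma)$ times in $Z_\sigma$.}
\end{equation}

By proposition \ref{structure} and the Lefschetz hyperplane theorem, $Y_\sigma$ is simply connected and $H_2(Y_\sigma,\ZZ)$ is torsion-free. By Poincar\'e duality, all its homology is then torsion-free. Both properties pass to the blow-up $X_\sigma$.

The group $H^2(Y_\sigma,\ZZ)=H^2(Z_\sigma,\ZZ)$ is the sum of the second cohomology groups of the factors, and its cubic form is the form $\mu$ of $Z_\sigma$. Let $e_A$ be the class of the exceptional divisor over $C_A$. We have
$$H^2(X_\sigma,\ZZ)=H^2(Y_\sigma,\ZZ)\oplus\bigoplus_{A\in\mathcal A}\ZZ e_A.$$
For $y,y'\in H^2(Y_\sigma,\ZZ)$ and $A\neq A'$, the products are
\begin{equation}\label{blowup}
e_Ae_{A'}=0,\qquad e_A\,y\,y'=0,\qquad e_A^2\,y=-\mu(y,A,h),\qquad e_A^3=-d_A,
\end{equation}
where $d_A=\mu(A,h,A+h)>0$ is the degree of the normal bundle of $C_A$.

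\begin{prop}\label{same}
The algebras $H^*(X_\sigma,\QQ)$ are all isomorphic. If $m(\sigma)=m(\tau)$, then $X_\sigma$ and $X_\tau$ are diffeomorphic.
\end{prop}

\begin{prop}\label{different}
If the graded rings $H^*(X_\sigma,\ZZ)$ and $H^*(X_\tau,\ZZ)$ are isomorphic, then $m(\sigma)=m(\tau)$.
\end{prop}

\subsubsection{Proof of proposition \ref{same}}

We use the classification of Wall and Jupp \cite{Wa, Ju}. It concerns closed, oriented, simply connected smooth $6$-manifolds with torsion-free homology. Two such manifolds are diffeomorphic if they have the same third Betti number, and if some isomorphism between their groups $H^2(\cdot,\ZZ)$ preserves the cubic form, the Stiefel--Whitney class $w_2$ and the linear form defined by $p_1$.

\begin{proof}
Suppose that $m(\sigma)=m(\tau)$. Both $Z_\sigma$ and $Z_\tau$ have $|I|$ factors. By (\ref{count}), a permutation of $I$ matches these factors in such a way that two corresponding ones are either the same $P^\delta$, or both have $\nu=0$. Take the identity on $H^2$ in the first case, and the integral isomorphism of proposition \ref{compare} in the second. The direct sum of these maps is an isomorphism
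$$\Psi:H^2(Z_\sigma,\ZZ)\ra H^2(Z_\tau,\ZZ)$$
which acts on $N^I$ by permuting the coordinates. In particular, it fixes $h$ and permutes $\mathcal A$.

By the K\"unneth formula, the class $c_1$ and the forms $\mu$ and $\varphi$ of a product are determined by $h$, $c_1$, $\mu$ and $\varphi$ on the factors. So $\Psi$ preserves them. If $k$ is the codimension of $Y$ in $Z$, then
$$c_1(Y)=c_1(Z)-kh,\qquad p_1(Y)=p_1(Z)-kh^2.$$
Hence $\Psi$ preserves the cubic forms and the classes $c_1$ and $c_2$ of $Y_\sigma$ and $Y_\tau$.

Extend $\Psi$ to $H^2(X_\sigma,\ZZ)$ by sending $e_A$ to $e_{\Psi(A)}$. By (\ref{blowup}), it still preserves the cubic form. The Chern classes of the blow-up are
$$c_1(X)=c_1(Y)-\sum_Ae_A,\qquad c_2(X)=c_2(Y)+\sum_A\big(A\,h-c_1(Y)\,e_A\big),$$
see \cite{GH}, chapter 4, section 6. So $\Psi$ preserves $c_1$ and $c_2$, and therefore $w_2$ and $p_1$. Conjugate varieties have the same Betti numbers, and the theorem of Wall and Jupp shows that $X_\sigma$ and $X_\tau$ are diffeomorphic.

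For arbitrary $\sigma$ and $\tau$, we use the rational isomorphisms of proposition \ref{compare} instead. The same argument shows that the cubic forms of $X_\sigma$ and $X_\tau$ are isomorphic over $\QQ$. By Poincar\'e duality, the rational cohomology algebra of a simply connected closed $6$-manifold is determined by its cubic form and its third Betti number.
\end{proof}

\subsubsection{Proof of proposition \ref{different}}

For $i\in I$, let $T_i\subset H^2(X_\sigma,\ZZ)$ be the lattice $T$ of the $i$-th factor of $Z_\sigma$. We are going to find these lattices in the cohomology ring. For $\xi\in H^2(X_\sigma,\RR)$, let $b_\xi$ be the symmetric bilinear form $(\eta,\eta')\mapsto\int\xi\,\eta\,\eta'$. Its rank is that of multiplication by $\xi$ from $H^2$ to $H^4$. So the set
$$\Sigma=\{\xi\in H^2(X_\sigma,\RR)\ :\ \mathrm{rk}\,b_\xi\leq2\}$$
depends only on the graded ring.

\begin{lem}\label{rank}
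The spaces $T_{i,\RR}$ are the maximal linear subspaces of dimension at least $3$ contained in $\Sigma$.
\end{lem}

\begin{proof}
Put $\mathcal T=\bigoplus_iT_{i,\RR}$, so that $H^2(Y_\sigma,\RR)=N^I_\RR\oplus\mathcal T$. Let $y_i$ denote the component in $T_{i,\RR}$ of a class $y$. Proposition \ref{structure} and the K\"unneth formula give, for $t\in T_{i,\RR}$,
\begin{equation}\label{product}
\mu(t,y,y')=(t,y_i)\,\lambda_i(y')+(t,y'_i)\,\lambda_i(y),
\end{equation}
where $\lambda_i$ is a linear form which vanishes on $\mathcal T$ and satisfies $\lambda_i(h)\neq0$. On the $i$-th copy of $N$, the form $\lambda_i$ is a multiple of $a$. On each other copy, it is a nonzero multiple of the degree $n\mapsto\int n\,h^{d-1}$. So the class of a fibre of $f$ in the $i$-th factor is killed by $\lambda_i$ and by no other $\lambda_j$. Hence no two of the $\lambda_i$ are proportional.

Formula (\ref{product}) and the hard Lefschetz theorem show that $\mathcal T$ is the orthogonal complement of $N^I_\RR$ for the nondegenerate form $\mu(\cdot,\cdot,h)$. For $t\in\mathcal T$, the classes $e_A$ are thus in the kernel of $b_t$, by (\ref{blowup}). By (\ref{product}), the rank of $b_t$ is twice the dimension of the span of those $\lambda_i$ for which $t_i\neq0$. Therefore
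$$\Sigma\cap\mathcal T=\bigcup_iT_{i,\RR}.$$

Now let $\xi=y+\sum_Ac_Ae_A$ be any element of $\Sigma$. The $e_A$ are pairwise orthogonal for $b_\xi$, and
$$b_\xi(e_A,e_A)=-\mu(y,A,h)-c_Ad_A,\qquad b_\xi(e_A,y')=-c_A\,\mu(y',A,h).$$
At most two of the $e_A$ can be non-isotropic. Among the isotropic ones, at most one has $c_A\neq0$. Indeed, the linear forms $\mu(\cdot,A,h)$ are pairwise non-proportional, so two such vectors would span an isotropic plane meeting the kernel of $b_\xi$ trivially. The rank would then be at least $4$.

So $c_A=0$ and $\mu(y,A,h)=0$ for all $A$ with at most three exceptions. These $A$ span $N^I_\RR$, which forces $y\in\mathcal T$. It follows that $b_\xi(e_A,e_A)=-c_Ad_A$ for all $A$, so at most two of the $c_A$ are nonzero.

Suppose that some $c_A$ and some component $t=y_i$ are both nonzero. Then $b_\xi(t,t)=b_\xi(t,e_A)=0$, while $b_\xi(t,h)\neq0$ and $b_\xi(e_A,e_A)\neq0$. So $b_\xi$ is nondegenerate on the span of $t$, $h$ and $e_A$, which is impossible.

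We have shown that $\Sigma$ contains the $T_{i,\RR}$, and is contained in their union with the planes $\RR e_A+\RR e_{A'}$. A linear subspace of a finite union of subspaces lies in one of them, and the lemma follows.
\end{proof}

\begin{proof}[End of the proof of proposition \ref{different}]
By proposition \ref{structure}, $T_i$ is the intersection of $T_{i,\RR}$ with $H^2(X_\sigma,\ZZ)$. Lemma \ref{rank} therefore shows that the graded ring $H^*(X_\sigma,\ZZ)$ determines the set of subgroups $T_i$. By (\ref{blowup}) and (\ref{product}), the product of two elements $t,t'\in T_i$ is $(t,t')$ times a fixed nonzero class in $H^4(X_\sigma,\QQ)$. So the ring determines the definite form on $T_i$ up to a scalar, and hence the number of its shortest nonzero vectors.

By (\ref{kiss}) and (\ref{count}), the sum of these numbers over $i\in I$ is
$$6\,|I|\,(2|G|-12)+6\,m(\sigma)\sum_{\delta\in\Gal(L/\QQ)}\nu(\delta).$$
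This integer is an invariant of the graded ring $H^*(X_\sigma,\ZZ)$. Since $\nu(\mathrm{Id})>0$, it determines $m(\sigma)$. This proves proposition \ref{different}, and completes the proof of theorem \ref{th}.
\end{proof}

\end{document}
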